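# Rational Equivalence of Analytic Cycles on Open Stein Manifolds

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine which analytic cycles on a Stein manifold $X$ are rationally equivalent to zero: they are exactly the cycles whose Totaro class in $MU^*(X)\otimes_{MU^*}\mathbb Z$ vanishes. No finiteness assumption is made on the topology of $X$, or on the components, multiplicities and singularities of the cycle. In particular, the analytic Chow groups of $X$ depend only on its homotopy type. The rational equivalence is obtained by pushing the cycle off larger and larger compact sets, using auxiliary algebraic varieties that satisfy the Oka principle.

## Preface

By the theorem of Oka and Serre, a divisor on a Stein manifold $X$ is principal if and only if its class in $H^2(X,\mathbb Z)$ is zero, and every class comes from a divisor. Let $CH^p(X)$ be the group of analytic cycles of codimension $p$ modulo rational equivalence. The theorem says that

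$$CH^p(X)\to H^{2p}(X,\mathbb Z)$$

is bijective for $p=1$.

In higher codimension, Atiyah and Hirzebruch [AH] showed that this map need not be surjective. Its image was studied by Buhštaber [Bu] and by Cornalba and Griffiths [CG], who showed that rational classes are analytic; see the survey [ABH]. For algebraic varieties, Totaro [To] later factored the cycle map through

$$\overline{MU}{}^*(X)=MU^*(X)\otimes_{MU^*}\mathbb Z .$$

These results do not address the other half of the Oka–Serre theorem: *when is an analytic cycle of codimension $p\ge2$ a sum of divisors of meromorphic functions?* As far as we know, no criterion has appeared in the literature. We prove the following one.

**Theorem.** *Let $X$ be a Stein manifold. An analytic cycle on $X$ is rationally equivalent to zero if and only if its class in $\overline{MU}{}^*(X)$ vanishes. More precisely, for every $p$ the refined cycle class is an isomorphism*

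$$\mathrm{cl}:CH^p(X)\xrightarrow{\ \sim\ }\overline{MU}{}^{2p}(X).$$

For example, every analytic cycle of positive codimension on a contractible Stein manifold is rationally equivalent to zero. On any Stein manifold, two members of a holomorphic family of cycles over a disc are rationally equivalent.

The substance of the theorem is injectivity, and the difficulty lies at infinity. The singularities of a cycle may grow worse without bound, so no finite amount of algebraic data describes it. Moreover, rational equivalences found on larger and larger compact sets have no reason to converge. We therefore work relative to a compact set $K$. We show that a cycle which misses $K$ and has zero class in $\overline{MU}{}^*(X,K)$ can be moved off any larger compact set $L$. The rational equivalence used misses $K$, and the new cycle has zero class in $\overline{MU}{}^*(X,L)$. The successive equivalences then form a locally finite sum.

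The paper is arranged as follows. Sections 1.1–1.3 collect what we need on analytic cycles, algebraic cobordism and the Oka principle. The construction of the cycle class in Section 1.1 is Totaro's, adapted to infinite sums. Section 1.4 derives the homotopy type of certain Hilbert schemes from the work of Elmanto, Hoyois, Khan, Sosnilo and Yakerson [EHKSY] and of Levine [L2].

Chapter 2 proves the theorem in six steps. Steps 1–3 construct classifying varieties for cobordism classes, using theorems of Kollár and Voisin [KV] and of Banecki [Ba]. Step 4 turns a null-homotopy into a rational equivalence. Steps 5 and 6 carry out the passage from $K$ to $L$.

Three further ideas are borrowed. The quadrics in Step 2 are those of Mohan Kumar and Nori and of [ADF]. Approximating a solution of an open condition in a dense localized subring goes back to Swan [Sw]. For the use of algebraic geometry over rings of functions on Stein compacta, compare Benoist [Be].

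# Chapter 1. Preliminaries

Throughout, $X$ is a connected Stein manifold of dimension $n$. A *domain* is a compact $\mathcal O(X)$-convex subset with smooth boundary, possibly empty. Regular sublevel sets of a strictly plurisubharmonic exhaustion function are domains.

Varieties are complex, irreducible and quasi-projective, except that finite covers may be disconnected. We use resolution of singularities for analytic spaces [Wl]. We write $\underline{MU}_k$ for the space representing $MU^k$.

## 1.1. Analytic cycles

### Cycles and chains

**Definition 1.1.1.** A *cycle* of codimension $p$ is a locally finite integral combination of irreducible closed analytic subsets of codimension $p$.

A *chain* is a family $\omega=(W_i,\varphi_i)$, where the $W_i$ form a locally finite family of irreducible closed analytic subsets of codimension $p-1$, and $\varphi_i$ is a nonzero meromorphic function on $W_i$. We put

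$$|\omega|=\bigcup W_i,\qquad \partial\omega=\sum\operatorname{div}\varphi_i .$$

The group $CH^p(X)$ consists of cycles modulo boundaries of chains.

Let $K$ be a domain. A cycle or chain is *off $K$* if its support misses $K$. We write $Z\sim_K Z'$ if $Z-Z'$ is the boundary of a chain off $K$. The same terms apply to finite algebraic cycles and chains.

### The refined cycle class

An element of $MU^{<0}\cdot MU^*(C,C_0)$ is called *decomposable*. We denote by $\overline{MU}{}^*(C,C_0)$ the quotient of $MU^*(C,C_0)$ by the decomposable elements.

**Lemma 1.1.2.** *Let $(C,C_0)$ have the homotopy type of a finite-dimensional CW pair. Then the maps*

$$\overline{MU}{}^2(C,C_0)\to H^2(C,C_0;\mathbb Z),\qquad \overline{MU}{}^{2k}(C)\to H^{2k}(C;\mathbb Z)\quad(k\le0)$$

*are injective.*

*Proof.* For finite complexes this is the theorem of Quillen and Wilson, see [To, Theorem 2.2].

A class of degree $2$ with zero image is pulled back from a skeleton of the homotopy fibre of $\underline{MU}_2\to K(\mathbb Z,2)$. This fibre has finite skeleta, so the finite case applies.

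A class of degree $2k\le0$ is the sum of a locally constant function $C\to MU^{2k}$ and a class pulled back from a finite skeleton of the identity component of $\underline{MU}_{2k}$. The second summand is decomposable by the finite case. For $k<0$ the first is decomposable because $MU^{2k}$ is finitely generated. For $k=0$ it is the image in $H^0$. ∎

Let $g:M\to X$ be a proper holomorphic map from a manifold of pure dimension $n-p$, with image missing $K$. A locally constant function $\nu:M\to\mathbb Z$ gives both a cycle $g_*[\nu]$ and a class $g_*\nu\in MU^{2p}(X,K)$. Every cycle off $K$ arises in this way.

**Proposition 1.1.3.**

(1) *The image of $g_*\nu$ in $\overline{MU}{}^{2p}(X,K)$ depends only on the cycle $Z=g_*[\nu]$. We denote it by $\mathrm{cl}_K(Z)$.*

(2) *Let $B$ be a connected Riemann surface. Let $\Sigma$ be a cycle of codimension $p$ on $X\times B$ which misses $K\times B$ and has no component in a fibre. Then $\mathrm{cl}_K(\Sigma_t)$ is independent of $t\in B$.*

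(3) *If $Z\sim_K0$, then $\mathrm{cl}_K(Z)=0$.*

*Proof.* (1) It suffices to treat the case $Z=0$. The images of the components of $M$ form a locally finite family. Let $N$ be the disjoint union of their resolutions. Choose a proper modification $\mu:M'\to M$ with $M'$ smooth and mapping properly to $N$ over $X$.

By Lemma 1.1.2, $\mu_*\mu^*\nu-\nu$ is decomposable. The direct image of $\mu^*\nu$ on $N$ has negative degree on the components of dimension less than $n-p$. On the other components it has degree zero, and its image in $H^0$ is given by the multiplicities of $Z$, which vanish. So this direct image is decomposable too.

(2) Let $M$ resolve the components of $\Sigma$, with projection $\varphi:M\to B$. Join $t_0$ and $t_1$ by an arc $I$, and put $S=\varphi^{-1}(I)$. Then $S$ is proper over $X$.

The divisor $\varphi^*(t_1-t_0)$, weighted by the multiplicities of $\Sigma$, has zero class in $H^2(M,M-S)$. Resolving its components gives a lift of this class to $MU^2(M,M-S)$. The lift is decomposable by Lemma 1.1.2. Push it forward to $X$ and apply (1).

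(3) Apply (2) to the graphs of the nonconstant $\varphi_i$, with $B=\mathbb P^1$. ∎

We put $\mathrm{cl}=\mathrm{cl}_\emptyset$. The theorem for $p=0,1$ follows from Lemma 1.1.2 and the Oka–Serre theorem. **From now on $p\ge2$.**

### Localization along a domain

For a nonempty domain $L$, let $A_L$ be the localization of $\mathcal O(X)$ at the functions without zeros on $L$.

**Lemma 1.1.4.** *The ring $A_L$ is regular and excellent, and is a filtered colimit of smooth $\mathbb C$-algebras. Its maximal ideals are the points of $L$. Its prime ideals correspond to the irreducible closed analytic subsets of $X$ that meet $L$, and this correspondence preserves codimensions and orders of vanishing.*

*Proof.* Suppose $g,g_1,\dots,g_r\in\mathcal O(X)$ and $g\in(g_i)\mathcal O_{X,z}$ for all $z\in L$. The coherent ideal $((g_i):g)$ is the unit ideal near $L$. By Cartan's theorems and the Oka–Weil theorem, it has a global section without zeros on $L$. Hence $g\in(g_i)A_L$.

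The coherent sheaf generated by any ideal of $\mathcal O(X)$ is generated along $L$ by finitely many elements of that ideal. The membership criterion just proved therefore shows that $A_L$ is noetherian, that its maximal ideals are the points $z\in L$, and that its completion at $z$ is $\widehat{\mathcal O}_{X,z}$. So $A_L$ is regular and $\mathcal O_{X,z}$ is flat over it.

By Rückert's Nullstellensatz and the same criterion, a radical ideal is the intersection of the ideals of the finitely many components of its zero set that meet $L$. This describes the primes. By Cartan's theorem A they generate reduced ideal sheaves, so flatness gives the assertions on codimensions and orders.

Embed $X$ in $\mathbb C^N$. Then $A_L$ is a quotient of the corresponding ring for $L\subset\mathbb C^N$, which is excellent by the Jacobian criterion [Ma, Theorem 102]. The colimit statement is Popescu's theorem [Po]. ∎

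## 1.2. Algebraic cobordism with supports

For a closed subset $S$ of a smooth variety $Y$, put $\Omega^q_S(Y)=MGL^{2q,q}_S(Y)$. Let $\mathbb L^{-k}=MU^{-2k}$ be the graded pieces of the Lazard ring. By [LM], [L1] and [Ho]:

- $\Omega^q_S(Y)$ is generated by the classes of projective morphisms $M\to Y$ with $M$ smooth of dimension $\dim Y-q$ and with image in $S$;
- $\Omega^*_S(Y)\otimes_{\mathbb L}\mathbb Z=CH^*_S(Y)$;
- restriction to an open subset is surjective.

Complex realization thus gives a map

$$\mathrm{cl}:CH^q_S(Y)\to\overline{MU}{}^{2q}(Y,Y-S)$$

that commutes with pullbacks. We use the same letter for a class in $\Omega^*$ and for its realization in $MU^*$.

For any subset $K\subset Y(\mathbb C)$, let $\Omega^q(Y,K)$ and $CH^q(Y,K)$ be the colimits of the groups with supports, taken over the closed sets $S$ that miss $K$.

**Lemma 1.2.1.** *For a point $y\in Y$ we have $\Omega^p(Y,y)=\Omega^p(Y)$ and $CH^p(Y,y)=CH^p(Y)$. For a coordinate ball $O\subset Y$ we have $MU^{2p}(Y,O)=MU^{2p}(Y)$, and likewise for $\overline{MU}$.*

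*Proof.* The groups $MGL^{i,p}$ and $H^{i,p}$ of the local ring $\mathcal O_{Y,y}$ vanish for $i>p$. In particular they vanish for $i=2p-1$ and $i=2p$, so the localization sequence gives the first assertion. The second holds because $MU^*$ vanishes in positive degrees. ∎

For regular noetherian $\mathbb C$-schemes, Bloch's formula $CH^q_S=H^q_S(-,\mathcal K_q)$ holds by [Pa]. So pullback of Chow groups with supports is defined and functorial for morphisms $\operatorname{Spec}A_L\to Y$ as well. For $K\subset L$ we define $CH^p(A_L,K)$ as above.

## 1.3. Elliptic varieties

**Definition 1.3.1.** An *elliptic variety* is a smooth affine variety $P$ with a morphism $s:P\times\mathbb A^m\to P$, called a *spray*, such that $s(w,0)=w$ and $s(w,-)$ is submersive at $0$ for every $w\in P$.

Affine spaces are elliptic, and so are products of elliptic varieties.

**Lemma 1.3.2.** *Let $W$ be a smooth affine rational variety and let $x\in\Omega^p(W)$. Then $x$ is pulled back from an elliptic variety.*

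*Proof.* Extend $x$ to a smooth projective compactification $\overline W$. By Banecki's theorem [Ba], a smooth projective rational variety admits a vector bundle $E\to\overline W$ and a morphism $E\to\overline W$ that is the identity on the zero section and is fibrewise submersive along it.

Let $P\to\overline W$ be an affine torsor under a vector bundle $F$ (Jouanolou's device). Since $E\times_{\overline W}P$ is affine, the above morphism lifts to a morphism $E\times_{\overline W}P\to P$ that is the identity on the zero section. Add the translations by $F$, and write both bundles on $P$ as quotients of trivial bundles. This gives a spray on $P$.

Finally, $W\to\overline W$ lifts to $P$ because $W$ is affine. ∎

We use Gromov's Oka principle in the following two forms ([Gr], [Fo, Theorem 5.4.4]). Here $P$ is elliptic and $K\subset X$ is a domain.

**(O1)** A continuous map $X\to P$ that is holomorphic near $K$ is homotopic to a holomorphic map, by a homotopy that is arbitrarily small on $K$.

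**(O2)** Suppose two holomorphic maps $X\to P$ are joined by a homotopy of maps that are holomorphic on a fixed neighbourhood of $K$. This homotopy can be deformed, with fixed ends, into a homotopy of holomorphic maps, by a deformation that is arbitrarily small on $K$.

**Proposition 1.3.3.** *Let $P$ be elliptic, let $K\subset L$ be domains, and let $G:X\to P$ be continuous and holomorphic near $L$. Let $\zeta$ be an algebraic cycle of codimension $p$ on $P$ whose support misses $G(L)$. Then there is an analytic cycle $Z$ off $L$ with*

$$\mathrm{cl}_L(Z)=G^*\mathrm{cl}(\zeta).$$

*If $\zeta=\partial\omega$ and $|\omega|$ misses $G(K)$, then $Z$ can be chosen with $Z\sim_K0$.*

*Proof.* By (O1) we may assume that $G$ is holomorphic.

We may also assume that $G$ is transverse to any given finite collection of holomorphic maps from manifolds to $P$. Indeed, fix compact subsets of $X$ and of their sources. By Sard's theorem, $s(G,v)$ is transverse to them on these subsets for almost all small $v\in\mathbb C^m$, and this condition is open. Repeat along exhaustions with rapidly decreasing $v$. Both the maps and the homotopies $s(G,tv)$ converge, and the total homotopy is small on $L$.

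Write $\omega=(W_i,a_i/b_i)$ with $a_i,b_i$ regular. Let $V$ run through the components of $\zeta$ and of the sets $W_i\cap\{a_ib_i=0\}$, and choose resolutions $\widetilde V\to V$. Choose a finite smooth stratification of $P$ such that:

- all $V$ and $W_i$ are unions of strata;
- $\widetilde V\to V$ is an isomorphism over the dense stratum $V^\circ$ of $V$;
- near $V^\circ$, the sheaves $\mathcal O_{W_i}/(a_i)$ and $\mathcal O_{W_i}/(b_i)$ have filtrations with quotients $\mathcal O_V$.

Make $G$ transverse to all strata and to all the maps $\widetilde V\to P$.

Then $G^{-1}(V)$ has pure codimension $p$, and $G^{-1}(V^\circ)$ is dense in it. This cycle is the direct image of the manifold $X\times_P\widetilde V$. By Proposition 1.1.3(1), the inverse image $Z=G^*\zeta$ has the required class.

The inverse images of the $W_i$ are generically reduced of codimension $p-1$. Along $V^\circ$ the map $G$ is Tor-independent of $\mathcal O_V$. Hence $a_i$ and $b_i$ remain nonzerodivisors there, with the same orders of vanishing. Thus $Z=\partial(G^*\omega)$. ∎

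## 1.4. Hilbert schemes of local complete intersections

For a smooth variety $M$, let $H_{d,N}(M)$ parametrize the pairs consisting of a local complete intersection subscheme $D\subset\mathbb A^N$ of length $d$ and a morphism $D\to M$. Such pairs are unobstructed and smoothable. So $H_{d,N}(M)$ is a smooth variety, and the total space of its universal family is smooth.

Placing two subschemes in parallel hyperplanes defines addition maps

$$H_{d,N}(M)\times H_{d',N}(M)\to H_{d+d',N+1}(M).$$

We stabilize by adding a fixed point, and let $H_\infty(M)$ be the homotopy colimit of the resulting spaces of complex points.

Let $\mathcal S(M)$ be the presheaf on smooth varieties whose value at $Y$ is the groupoid of finite flat local complete intersection covers $Y'\to Y$ with a morphism $Y'\to M$. It is a commutative monoid under disjoint union.

**Proposition 1.4.1** ([EHKSY, §§3.4, 4.1, 5.1]). *The map*

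$$\coprod_d\operatorname*{colim}_N H_{d,N}(M)\to\mathcal S(M)$$

*is a motivic equivalence. The group completion of $\mathcal S(M)$ is motivically equivalent to $\Omega^\infty(MGL\wedge M_+)$, as a commutative monoid and naturally in $M$.*

Let $\mathrm{Re}$ denote complex realization. On presheaves it preserves colimits and finite products, and hence bar constructions and group completions. It inverts motivic equivalences and étale stalkwise equivalences [DI]. The next lemma may well be known to experts.

**Lemma 1.4.2.** *There is an equivalence of infinite loop spaces*

$$\mathrm{Re}\,\Omega^\infty\Sigma^{2p,p}MGL\simeq\underline{MU}_{2p}.$$

*Proof.* For a motivic spectrum $E$, let $E_0$ be its underlying Nisnevich sheaf of spectra. There is a natural map $\mathrm{Re}\,E_0\to\mathrm{Re}\,E$. If $E_0$ is connective, then $\mathrm{Re}\,E_0$ is the connective spectrum delooping $\mathrm{Re}\,\Omega^\infty E$, because $\mathrm{Re}$ commutes with iterated bar constructions.

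So we must show that $\mathrm{Re}\,E_0\to\mathrm{Re}\,E$ is an equivalence for $E=\Sigma^{2p,p}MGL$. We check this modulo each prime $\ell$ and rationally.

By rigidity [HY], the constant sheaf with value $E_0(\mathbb C)/\ell$ maps to $E_0/\ell$ by an equivalence on the henselian local rings at closed points. This map is therefore an étale stalkwise equivalence, and

$$\mathrm{Re}\,E_0/\ell\simeq E_0(\mathbb C)/\ell .$$

Levine [L2, §7] proved that $E_0(\mathbb C)/\ell\to\mathrm{Re}\,E/\ell$ is an equivalence for suspension spectra of smooth varieties. Taking colimits, the same holds for every effective $E$, and in particular for ours.

Rationally, $E$ is a sum of spectra $\Sigma^{2j,j}H\mathbb Q$ with $j\ge0$ [NSØ]. Each map

$$\mathrm{Re}\,(\mathbb Q(j)[2j])\to\mathbb Q[2j]$$

is split surjective, by the class of a point on $(\mathbb P^1)^{\wedge j}$. The sum of the sheaves $\mathbb Q(j)[2j]$ over $j\ge0$ is $(KGL_0)_{\mathbb Q}$. The sheaf $KGL_0$ is connective with underlying space $\mathbb Z\times BGL$, which realizes to $\mathbb Z\times BU$. Comparing rational homotopy groups shows that each of these split surjections is an equivalence. ∎

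Put $T=(\mathbb P^1)^p$ and $T^\circ=T-\{0\}$. We stabilize with a point of $T^\circ$.

**Proposition 1.4.3.** *For connected finite complexes $C$ there is a natural exact sequence of abelian groups*

$$[C,H_\infty(T^\circ)]\to[C,H_\infty(T)]\xrightarrow{\ \eta'\ }MU^{2p}(C)\to0 .$$

*Proof.* Let $M$ be $T$ or $T^\circ$. Both are simply connected. For $N\ge2$, the dense open subset of $H_{d,N}(M)$ where $D$ is reduced has the symmetric group as its fundamental group. A transposition becomes trivial in $H_{d,N}(M)$, as the family $\{z^2=t\}$, $|t|\le1$, shows. So $H_\infty(M)$ is simply connected.

By the group completion theorem [MS] and Proposition 1.4.1,

$$\mathbb Z\times H_\infty(M)\simeq\mathrm{Re}\,\Omega^\infty(MGL\wedge M_+).$$

The cofibre sequence

$$MGL\wedge T^\circ_+\to MGL\wedge T_+\to\Sigma^{2p,p}MGL$$

splits, since the top cell of $T$ splits off stably. Now apply Lemma 1.4.2. ∎

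# Chapter 2. Comparison of rational equivalence and cobordism

We now prove the theorem. The first three steps take place in algebraic geometry and topology. The Stein manifold enters in Step 4.

## Step 1

We represent algebraic cobordism classes by morphisms to Hilbert schemes.

**Proposition 2.1.** *Let $Y$ be a smooth affine variety. Every $x\in\Omega^p(Y)$ has the form $\pi_*\varphi^*[0]$, where $\pi:Y'\to Y$ is finite flat, $Y'$ is smooth, and $\varphi:Y'\to T$ is a morphism.*

*Proof.* First let $Y$ be smooth and projective. For $q\ge0$, let $R^q(Y)\subset\Omega^q(Y)$ be generated by the classes

$$\pi_*\big(c_1(\mathcal L_1)\cdots c_1(\mathcal L_q)\big),$$

where $\pi$ is a finite flat cover with smooth source and the $\mathcal L_i$ are globally generated. In (a)–(d) we show that $R^q=\Omega^q$. We write $h$ for the hyperplane class on a projective space.

(a) Let $Y_1\to Y$ be flat and projective of relative dimension $r\ge1$, with $Y_1$ smooth. Let $\mathcal L$ and $\mathcal A$ be globally generated line bundles on $Y_1$, and suppose that the sections of $\mathcal A$ embed each fibre. For $m\ge\max(1,\dim Y)$, a general member of $|\mathcal L\otimes\mathcal A^m|$ is smooth, and is flat over $Y$ of relative dimension $r-1$. Indeed, containing a given component of a fibre imposes at least $m+1>\dim Y$ conditions.

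(b) Let $\mathcal L_1,\dots,\mathcal L_k$ be globally generated on $Y$. By (a), general divisors of the bundles $\mathcal L_i\boxtimes\mathcal O(m)$ on $Y\times\mathbb P^k$ intersect in a finite flat cover $\pi:Y'\to Y$ with $Y'$ smooth. Intersecting with $Y\times\{\mathrm{pt}\}$ gives

$$\pi_*(h^k)=c_1(\mathcal L_1)\cdots c_1(\mathcal L_k).$$

(c) We claim that $\mathbb L^{-k}R^q\subset R^{q-k}$ for $q\ge k$. We use induction on $k$, the case $k=0$ being clear.

By (b), the projection formula and Kleiman's transversality theorem, it suffices to show that $ah^k\in R^0(\mathbb P^k)$ for $a\in\mathbb L^{-k}$. Let $N$ be a smooth projective variety of dimension $k$, and let $\nu:N\to\mathbb P^k$ be finite. Write

$$\nu_*1=\sum_{j=0}^kb_jh^j,\qquad b_j\in\mathbb L^{-j},\quad b_0=\deg\nu .$$

By induction, $b_kh^k\in R^0$. Pushing forward to a point gives $[N]=\sum b_j[\mathbb P^{k-j}]$. For $0<j<k$, the class $b_j[\mathbb P^{k-j}]h^k$ lies in $R^0$, again by induction. Hence

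$$\big([N]-\deg\nu\cdot[\mathbb P^k]\big)h^k\in R^0(\mathbb P^k).$$

Take $N=\mathbb P^k$ and $\deg\nu=m^k$. The numbers $m^k-1$ have greatest common divisor $1$, so $[\mathbb P^k]h^k\in R^0$. Then $[N]h^k\in R^0$ for all $N$, which proves the claim.

(d) By the main theorem of Kollár and Voisin [KV], $CH^q(Y)$ is generated by direct images of products of divisors under flat morphisms from smooth projective varieties. Write the divisors as differences of sufficiently ample ones, and use (a) to lower the relative dimension to zero. This shows that $R^q\to CH^q$ is onto. Therefore

$$\Omega^q=R^q+\sum_{k>0}\mathbb L^{-k}\Omega^{q+k}.$$

Descending induction on $q$, together with (c), gives $R^q=\Omega^q$.

Now let $Y$ be affine. Extend $x$ to a smooth compactification, and apply (b) with $k=1$ to each factor. This expresses $x$ as a sum of classes $\pm\pi_*\varphi^*[0]$.

It remains to remove the signs. Let $\mathcal L$ be the pullback of $\mathcal O(1)$ under the first coordinate of $\varphi$. On the affine scheme $Y'$ the sequence $0\to\mathcal L^{-1}\to\mathcal O^2\to\mathcal L\to0$ splits, so $\mathcal L^{-1}$ also defines a morphism to $\mathbb P^1$. Since $c_1(\mathcal L)^2=0$, we have $c_1(\mathcal L^{-1})=-c_1(\mathcal L)$. So all signs can be made positive, and we take the disjoint union of the covers. ∎

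The universal family defines a class $\eta=\pi_*\varphi^*[0]$ on $H_{d,N}(T)$, supported in the complement of $H_{d,N}(T^\circ)$. Embed $Y'$ in $Y\times\mathbb A^N$. Proposition 2.1 then says that $x$ is the pullback of $\eta$ by a morphism $Y\to H_{d,N}(T)$.

**Proposition 2.2.** *The sequence of Proposition 1.4.3 remains exact when $\eta'$ is replaced by pullback of $\eta$.*

*Proof.* Pullback of $\eta$ is additive and vanishes on $[C,H_\infty(T^\circ)]$. So it equals $u\circ\eta'$ for a natural endomorphism $u$ of $MU^{2p}(C)$.

The smooth affine quadric of dimension $2k$ is homotopy equivalent to $S^{2k}$, and a linear subspace of dimension $k$ generates its reduced cobordism. So $u$ is surjective on even spheres, by Proposition 2.1. On odd spheres the groups vanish. All these groups are finitely generated, so $u$ is bijective on spheres.

Since $\underline{MU}_{2p}$ has finite skeleta, $u$ is induced by a self-map of this space. That self-map is then a weak equivalence. ∎

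## Step 2

We transport a class to an elliptic variety, while contracting to a point a subvariety that misses its support.

**Proposition 2.3.** *Let $Y$ be a smooth affine variety, let $Y_0\subset Y$ be closed, and let $x\in\Omega^p(Y,Y_0)$. There are an elliptic variety $P$, a point $o\in P$, a class $\xi\in\Omega^p(P)=\Omega^p(P,o)$ and a morphism $c:Y\to P$ such that*

$$c(Y_0)\subset\{o\},\qquad c^*\xi=x\ \text{ in }\Omega^p(Y,Y_0).$$

*Proof.* By Lemmas 1.3.2 and 1.2.1, it suffices to construct these data with a smooth affine rational variety $W$ in place of $P$.

Write $x=\sum n_j[M_j\to Y]$, where the $M_j$ map into a closed subscheme $S\ne Y$ that misses $Y_0$. Let $I=(g_1,\dots,g_r)$ be the ideal of $S$.

*A finite cover of affine space.* Embed $Y$ in $\mathbb A^N$. Realize its normal bundle $V\to Y$ as a complement to the tangent bundle. The map $e:V\to\mathbb A^N$, $(y,v)\mapsto y+v$, is étale along the zero section. Let $J$ be the ideal of the zero section.

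The algebra $\mathcal O(V)$ is generated by $e_1,\dots,e_N$ and finitely many elements $u_1,\dots,u_m$ of $J^2$. Eliminate $u_m,\dots,u_1$ in turn as in Nagata's proof of Noether normalization, subtracting powers of the eliminated generator from the others. We get a finite morphism

$$\pi:V\to\mathbb A^N,\qquad\pi\equiv e\pmod{J^2}.$$

It is flat, and it is étale along the zero section.

*The variety $W$.* Let $Q\subset V\times\mathbb A^{1+r}$ be defined by

$$z(1-z)=g_1y_1+\dots+g_ry_r .$$

It is smooth over $V$, and its generic fibre is an affine space. Let $W\to\mathbb A^N$ be the Weil restriction of $Q$ along $\pi$. This morphism is also smooth and affine, with an affine space as generic fibre. So $W$ is a smooth affine rational variety. Let $o\in W$ be the point over $0\in\mathbb A^N$ given by $z=y_i=0$.

*The class $\xi$.* Put $W'=W\times_{\mathbb A^N}V$. It is finite over $W$ and smooth over $Y$, and it carries the function $z$. On $M_j\times_YW'$ we have $z(1-z)=0$. Let $M'_j$ be the open and closed part where $z=1$. It is smooth, it is projective over $W$, and its image misses $o$. Put

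$$\xi=\sum n_j[M'_j\to W].$$

*The morphism $c$.* Choose $\lambda\in\mathcal O(Y)$ that vanishes on $Y_0$ and satisfies $\lambda\equiv1\pmod{I^2}$. Define $Y\to\mathbb A^N$ by $y\mapsto\lambda(y)y$, and let $Y'=Y\times_{\mathbb A^N}V$. There are two morphisms from $Y'$ to $Y$: the projection $q$, and the composite $\rho:Y'\to V\to Y$.

Over the subscheme defined by $I^2$, the zero section of $V$ gives a section of $q$. On this section $\rho=q$, and $q$ is étale along it. Let $S^\sharp\cong S$ be its part over $S$. Near $S^\sharp$ we have

$$\rho^*I+q^*I^2=q^*I,$$

so $\rho^*I=q^*I$ there by Nakayama's lemma. Thus $S^\sharp$ is open and closed in the scheme $\rho^{-1}(S)$.

Choose $z_0\in\mathcal O(Y')$ equal to $1$ on $S^\sharp$ and to $0$ on the rest of $\rho^{-1}(S)$. Put $z=(q^*\lambda)z_0$. Then $z_0(1-z)=\sum(\rho^*g_i)y_i'$ for some functions $y'_i$. Put $y_i=(q^*\lambda)y_i'$. The functions $z,y_i$ define a morphism $Y'\to Q$ over $V$, that is, a morphism $c:Y\to W$. It maps $Y_0$ to $o$.

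Finally, there is an equality of schemes

$$M_j'\times_WY=M_j\times_SS^\sharp=M_j .$$

This fibre product is smooth of the expected dimension. Hence $c$ is transverse to $M_j'\to W$, and $c^*\xi=x$. ∎

We will apply this in the following situation. Let $x\in\Omega^p_S(Y)$, where $S$ is defined by $g_1,\dots,g_r$. Then the pullback of $x$ to $Y\times\mathbb A^r$ is supported away from the closed subvariety

$$Y^\circ=\Big\{(y,h):\ \sum g_i(y)h_i=1\Big\}. \tag{$*$}$$

Note that $Y^\circ\to Y-S$ is a bundle of affine spaces.

## Step 3

**Proposition 2.4.** *Fix an integer $k$.*

(1) *There are an elliptic variety $P$ and a class $\xi\in\Omega^p(P)$ such that, for every CW complex $C$ of dimension at most $k$, every class in $MU^{2p}(C)$ is a pullback of $\xi$.*

(2) *Let $Y$ be a smooth affine variety and let $x\in\Omega^p(Y)$. There are an elliptic variety $P$, a class $\xi\in\Omega^p(P)$ and a morphism $\gamma:Y\to P$ with $\gamma^*\xi=x$ and with the following property. If $\dim C\le k$ and $f:C\to Y$ satisfies $f^*x=0$ in $MU^{2p}(C)$, then $\gamma f$ is null-homotopic.*

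*Proof.* Let $H\to H_{d,N}(T)$ be an affine torsor under a vector bundle. Let $H-S$ be the preimage of $H_{d,N}(T^\circ)$. Apply Proposition 2.3 to $\eta$ in the situation $(*)$, and restrict the resulting morphism to $H\times0$. We get a morphism $c:H\to P$ to an elliptic variety with $c^*\xi=\eta$. Its restriction to $H-S$ is null-homotopic, because $H^\circ\to H-S$ has a continuous section.

(1) By Proposition 2.2, the tautological class on the finite $k$-skeleton of $\underline{MU}_{2p}$ is pulled back from $\eta$ on some $H_{d,N}(T)$. Take the corresponding $P$.

(2) The homotopy fibre of $x:Y\to\underline{MU}_{2p}$ is the total space of a fibration over the finite homotopy type $Y$, with fibre $\underline{MU}_{2p-1}$. So it has a connected CW model with finite skeleta. Let $\Phi$ be its $(k+1)$-skeleton. Every $f$ as in the statement factors through $\Phi$ up to homotopy.

Represent $x$ by a morphism $Y\to H_{d,N}(T)$. By Proposition 2.2, after increasing $d$ and $N$, the composite $\Phi\to H_{d,N}(T)$ is homotopic to a map into $H_{d,N}(T^\circ)$. Lift the morphism from $Y$ to $H$, and let $\gamma$ be its composite with $c$. ∎

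Both assertions hold equally for pointed maps and pointed homotopies, since $P$ is connected.

## Step 4

We turn a null-homotopy into a rational equivalence with controlled support.

**Proposition 2.5.** *Let $Y$ be a smooth affine variety, let $y_0\in Y$, and let $x\in\Omega^p(Y)$. Let $\zeta$ be a cycle that misses $y_0$ and represents the image of $x$ in $CH^p(Y)$. There is a coordinate ball $O\ni y_0$, depending only on these data and on $n$, with the following property.*

*Let $K\subset\operatorname{int}L$ be domains in a Stein manifold $X$ of dimension $n$. Let $f:X\to Y$ be continuous and holomorphic near $L$. Suppose that $f(K)\subset O$ and that $f^*x=0$ in $MU^{2p}(X,K)$.*

*Then there are a cycle $\zeta'$ and a chain $\omega$ on some $Y\times\mathbb A^N$ with*

$$\zeta\times\mathbb A^N-\zeta'=\partial\omega,$$

*and a continuous map $v:X\to\mathbb C^N$, holomorphic near $L$, such that $G=(f,v)$ satisfies:*

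(1) *$G(K)$ misses $|\omega|$ and $|\zeta|\times\mathbb A^N$;*

(2) *$G(L)$ misses $|\zeta'|$;*

(3) *$G^*\mathrm{cl}(\zeta')=0$ in $\overline{MU}{}^{2p}(X,L)$.*

*Proof.* *The choice of $O$.* Take $\gamma:Y\to P$ and $\xi$ from Proposition 2.4(2), with $k=2n$. Put $o=\gamma(y_0)$, and let $s:P\times\mathbb A^m\to P$ be the spray. Let $\theta$ be a cycle that misses $o$ and represents the image of $\xi$ in $CH^p(P)$.

We have $\gamma^*\theta=\zeta$ in $CH^p(Y)$. By homotopy invariance, $s^*\theta=\mathrm{pr}^*\theta$ in $CH^p(P\times\mathbb A^m)$. By Lemma 1.2.1, these equalities hold already with supports in closed sets

$$S_1\not\ni y_0\qquad\text{and}\qquad S_2\not\ni(o,0),$$

respectively. Choose a neighbourhood $O_P$ of $o$ and $\varepsilon>0$ such that $O_P\times\{|v|<\varepsilon\}$ misses $S_2$. Choose $O$ disjoint from $S_1$ and with $\gamma(O)\subset O_P$.

*A holomorphic null-homotopy.* Contract $f$ radially to $y_0$ near $K$, and extend this homotopy to $X$. The resulting map is constant on a collar neighbourhood $K'$ of $K$. It pulls $x$ back to zero on $X/K'$. By Proposition 2.4(2), its composite with $\gamma$ is null-homotopic relative to $K'$.

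We thus obtain a homotopy $F'_t:X\to P$ from $\gamma f$ to the constant map $o$. Each $F'_t$ is holomorphic near $K$ and sends $K$ into $O_P$.

Apply (O2) on a small Stein neighbourhood of $L$. It deforms $F'_t$ there, with fixed ends, into a homotopy $F_t$ of holomorphic maps with $F_t(K)\subset O_P$.

*Lifting to the spray.* The surjections $\partial_vs(F_t,0)$ have holomorphic right inverses that depend continuously on $t$. Take a fine subdivision $0=t_0<\dots<t_l=1$. By the inverse function theorem, near $L$ we have

$$F_t=s(F_{t_{j-1}},v_{j,t}),\qquad t_{j-1}\le t\le t_j .$$

Here $v_{j,t}$ is holomorphic, continuous in $t$, zero at $t=t_{j-1}$, and of norm less than $\varepsilon$. Extend the $v_{j,t}$ continuously to $X$, using a cutoff function equal to $1$ near $L$. Put

$$v=(v_{1,t_1},\dots,v_{l,t_l}),\qquad N=ml .$$

Define morphisms $\gamma_j:Y\times(\mathbb A^m)^l\to P$ by

$$\gamma_0(y,u)=\gamma(y),\qquad\gamma_j(y,u)=s(\gamma_{j-1}(y,u),u_j).$$

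Then $\gamma_jG=F_{t_j}$ near $L$.

*The cycles.* Let $\zeta'$ represent $\gamma_l^*\theta$ in the Chow group with supports in $\gamma_l^{-1}|\theta|$. Since $\gamma_lG(L)=\{o\}$, condition (2) holds.

The classes $\gamma_{j-1}^*\theta$ and $\gamma_j^*\theta$ agree with supports in $(\gamma_{j-1},u_j)^{-1}(S_2)$. This set misses $G(K)$, and so does $S_1\times\mathbb A^N$. Adding these equalities gives a chain $\omega$ satisfying (1).

Finally, the extended $v_{j,t}$ define a homotopy on all of $X$ from $\gamma f$ to $\gamma_lG$, which restricts to $F_t$ on $L$. Traverse it backwards and then follow $F'_t$. This is a null-homotopy of $\gamma_lG$ whose restriction to $L$ is a contractible loop of maps. By the homotopy extension property, $\gamma_lG:(X,L)\to(P,o)$ is null-homotopic as a map of pairs. Hence

$$G^*\mathrm{cl}(\zeta')=(\gamma_lG)^*\mathrm{cl}(\theta)=0 .\qquad\blacksquare$$

In the next two steps we use the following construction, which removes decomposable terms.

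**Construction 2.6.** Let $\beta=\sum a_iy_i\in MU^{2p}(X,K)$ be decomposable, with $a_i\in\mathbb L^{<0}$ and $y_i\in MU^{2p_i}(X,K)$, $p_i>p$. Take $(P_i,\xi_i)$ from Proposition 2.4(1), in degree $p_i$ and with $k=2n$. Choose points $o_i\in P_i$.

The class $y_i$ is the pullback of $\xi_i$ by a map that equals $o_i$ near $K$. By (O1), there are then holomorphic maps $f_i:X\to P_i$ with $f_i^*\xi_i=y_i$ and with $f_i(K)$ as close to $o_i$ as we wish. The varieties $P_i$ do not depend on the required closeness. The classes $a_i\xi_i$ have zero image in Chow groups.

## Step 5

**Proposition 2.7.** *Let $K\subset\operatorname{int}L$ be regular sublevel sets of a strictly plurisubharmonic exhaustion function. Let $Z$ be a cycle off $K$ with $\mathrm{cl}_K(Z)=0$. Then $Z\sim_KZ'$ for some cycle $Z'$ off $L$.*

*Proof.* We may assume $L\ne\emptyset$. Put $A=A_L$. The finitely many components $V_j$ of $Z$ that meet $L$, with their multiplicities $n_j$, define a cycle $Z_A$ on $\operatorname{Spec}A$.

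It suffices to show that $Z_A=0$ in $CH^p(A,K)$. Indeed, by Lemma 1.1.4 a chain on $\operatorname{Spec}A$ that misses $K$ is an analytic chain on all of $X$ that is off $K$. Its algebraic and analytic boundaries differ by a cycle off $L$.

*An algebraic model.* Since $A$ is excellent, the subscheme of $\operatorname{Spec}A$ corresponding to $V_j$ has a projective resolution $\widetilde V_j\subset\mathbb P^e_A$ [Te]. This resolution is locally cut out by $e+p$ equations. Both the equations and this property descend along a morphism

$$f_0:\operatorname{Spec}A\to Y_1$$

to a smooth affine variety. We obtain closed subschemes $M_j\subset\mathbb P^e_{Y_1}$. We also regard $f_0$ as a holomorphic map on a neighbourhood of $L$.

Over $f_0(L)$, the local equations of $M_j$ have independent differentials, because their pullbacks do. The locus where independence fails has closed image in $Y_1$. This image misses the closed points of $\operatorname{Spec}A$, and hence all of $\operatorname{Spec}A$. Replace $Y_1$ by an affine torsor under a vector bundle over its complement, and lift $f_0$.

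Now the $M_j$ are smooth, and $f_0$ is transverse to $M_j\to Y_1$ near $L$. Let $S$ be the union of the images of the $M_j$. It misses $f_0(K)$. Put

$$x_1=\sum n_j[M_j\to Y_1]\in\Omega^p_S(Y_1).$$

The Chow class of $x_1$ pulls back to $Z_A$. Indeed, the pullback is supported on the $V_j$, and transversality gives the correct multiplicities at their generic points.

After clearing denominators, the equations of $\widetilde V_j$ define an analytic subspace of $X\times\mathbb P^e$. Take its component dominating $V_j$ and resolve its singularities. This changes nothing over a neighbourhood of $L$. Also resolve the components of $Z$ that miss $L$. We obtain a lift

$$\beta\in MU^{2p}(X,K)$$

of $\mathrm{cl}_K(Z)$, whose restriction to a neighbourhood of $L$ is $f_0^*x_1$. By hypothesis $\beta$ is decomposable, and we apply Construction 2.6 to it.

*Bringing $K$ near a point.* Let $g_1,\dots,g_r$ define $S$. Proposition 2.3, in the situation $(*)$, gives

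$$c:Y_1\times\mathbb A^r\to P,\qquad c(Y_1^\circ)\subset\{o\},$$

and a class $\xi$ supported in a closed set $S_P\not\ni o$. The equality $c^*\xi=x_1$ holds with supports in a closed set $S'$ that misses $Y_1^\circ$.

By Cartan's theorem B, there is a holomorphic map $h^0$ near $K$ with $(f_0,h^0)(K)\subset Y_1^\circ$. Approximate $h^0$ on $K$ by $h\in\mathcal O(X)^r$. Then $(f_0,h)(K)$ misses $S'$, and $c(f_0,h)(K)$ is as close to $o$ as we wish.

*Applying Step 4.* Put

$$Y=P\times\prod P_i,\qquad y_0=(o,(o_i)),\qquad x=\xi-\sum a_i\xi_i .$$

Let $\zeta$ be the pullback to $Y$ of a cycle representing the image of $\xi$ in $CH^p_{S_P}(P)$. It represents the Chow class of $x$. These data determine the ball $O$ of Proposition 2.5.

Now choose $h$ and the $f_i$ so that the morphism

$$f=\big(c(f_0,h),(f_i)\big):\operatorname{Spec}A\to Y$$

sends $K$ into a small product of balls contained in $O$ and missing $S_P\times\prod P_i$. Then $f^*\zeta=Z_A$ in $CH^p(A,K)$. On a slightly larger open sublevel set $X'\supset L$ we have

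$$f^*x=\beta-\sum a_iy_i=0\quad\text{in }MU^{2p}(X',K).$$

Apply Proposition 2.5 on $X'$; its proof does not use connectedness of the source.

Conditions (1) and (2) are open. By the Oka–Weil theorem we may therefore take $v\in\mathcal O(X)^N$. Then $G=(f,v)$ is a morphism $\operatorname{Spec}A\to Y\times\mathbb A^N$. By (2), the closed set $G^{-1}|\zeta'|$ has no closed points, so it is empty. By (1), pulling back the relation $\zeta\times\mathbb A^N-\zeta'=\partial\omega$ gives $Z_A=0$ in $CH^p(A,K)$. ∎

## Step 6

The class $\mathrm{cl}_L(Z')$ of the cycle just obtained need not vanish. We correct it and then pass to the limit.

**Proposition 2.8.** *Let $K\subset\operatorname{int}L$ be domains. Every element $\kappa$ of the kernel of*

$$\overline{MU}{}^{2p}(X,L)\to\overline{MU}{}^{2p}(X,K)$$

*equals $\mathrm{cl}_L(B)$ for a cycle $B$ off $L$ with $B\sim_K0$.*

*Proof.* Lift $\kappa$ to $\beta\in MU^{2p}(X,L)$. By Proposition 2.4(1), we have $\beta=f_0^*\xi$ for a continuous map $f_0:X\to P$ to an elliptic variety, equal to a constant $o$ near $L$.

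The image of $\beta$ in $MU^{2p}(X,K)$ is decomposable. Apply Construction 2.6 to it, and put

$$Y=P\times\prod P_i,\qquad x=\xi-\sum a_i\xi_i,\qquad f=(f_0,(f_i)).$$

Let $\zeta$ be the pullback to $Y$ of a cycle on $P$ that misses $o$ and represents the Chow class of $\xi$. Then $f(L)$ misses $|\zeta|$, and $f^*\mathrm{cl}(\zeta)=\kappa$.

If the $f_i(K)$ are close enough to the $o_i$, then Proposition 2.5 applies to $f$. The cycle $\zeta\times\mathbb A^N-\zeta'=\partial\omega$ misses $G(L)$. By condition (3), its class pulls back to $\kappa$. The variety $Y\times\mathbb A^N$ is elliptic, so Proposition 1.3.3 gives $B$. ∎

*Proof of the Theorem.* By Proposition 2.4(1), every class in $\overline{MU}{}^{2p}(X)$ has the form $G^*\mathrm{cl}(\zeta)$ for an algebraic cycle $\zeta$ on an elliptic variety. Proposition 1.3.3 with $L=\emptyset$ then gives surjectivity.

For injectivity, let $\mathrm{cl}(Z)=0$. Exhaust $X$ by regular sublevel sets

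$$\emptyset=K_0\subset K_1\subset K_2\subset\cdots,\qquad K_j\subset\operatorname{int}K_{j+1}.$$

We construct cycles $Z_j$ off $K_j$, starting with $Z_0=Z$, such that

$$\mathrm{cl}_{K_j}(Z_j)=0,\qquad Z_j\sim_{K_j}Z_{j+1}.$$

Given $Z_j$, Proposition 2.7 provides a cycle $Z'$ off $K_{j+1}$ with $Z_j\sim_{K_j}Z'$. By Proposition 1.1.3(3), the class $\mathrm{cl}_{K_{j+1}}(Z')$ maps to zero in $\overline{MU}{}^{2p}(X,K_j)$. Take $B$ from Proposition 2.8 for this class, and put $Z_{j+1}=Z'-B$.

Write $Z_j-Z_{j+1}=\partial\omega_j$ with $\omega_j$ off $K_j$. The union $\omega$ of the families $\omega_j$ is locally finite, so it is a chain. Every compact set misses $Z_j$ for large $j$. Therefore $Z=\partial\omega$. ∎

**Corollary 2.9.** *Let $X$ be a Stein manifold of dimension $n$.*

(1) *The groups $CH^p(X)$ depend only on the homotopy type of $X$. If $X$ is contractible, they vanish for $p>0$.*

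(2) *Any two members of a holomorphic family of cycles over a connected Riemann surface are rationally equivalent.*

(3) *There is an integer $e(n)>0$ such that $e(n)Z$ is rationally equivalent to zero for every cycle $Z$ that is homologous to zero. One cannot always take $e(n)=1$.*

*Proof.* Part (1) is immediate, and part (2) follows from Proposition 1.1.3(2).

For (3), recall that $X$ has the homotopy type of a complex of dimension at most $n$, and that the $k$-invariants of $MU$ have finite order. So there is an integer $e>0$, depending only on $n$, such that $e$ times any integral class on $X$ lifts to $MU^*(X)$.

Let $y\in MU^{2p}(X)$ have zero image in $H^{2p}(X,\mathbb Z)$. Its leading term in the Atiyah–Hirzebruch spectral sequence is represented in $H^{2p+2i}(X,\mathbb Z)\otimes MU^{-2i}$ for some $i>0$. Thus $ey$ is a decomposable class plus a class of higher filtration. Iterating, $e^ny$ is decomposable, and the theorem gives the first assertion with $e(n)=e^n$.

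Finally, Totaro [To, §7] constructs a smooth projective variety with a homologically trivial algebraic cycle whose class in $\overline{MU}{}^*$ is nonzero. Pull this cycle back to an affine torsor under a vector bundle. The result is a homologically trivial cycle on a Stein manifold that is not rationally equivalent to zero. ∎
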